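\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\fu}{{\mathfrak u}}
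\newcommand{\fw}{{\mathfrak w}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\La}{\Lambda}
\newcommand{\Mloc}{{\rm M}^{\rm loc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\wti}{\widetilde}

\begin{document}

\title[Semi-stable integral models]{Semi-stable integral models for Shimura varieties\\ of symplectic and unitary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Siegel modular varieties of any genus, with any parahoric level at an odd prime $p$, have semi-stable models over $\Z_p$. The same holds for PEL Shimura varieties of linear, unramified unitary and symplectic type, over any field which splits the center of the endomorphism algebra. The corresponding local models need not have an equivariant semi-stable resolution over this field. We use a blow-up which comes from the local model, followed by a second one which depends on general sections of the de Rham bundle.
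\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{} The natural $p$-adic integral models of Shimura varieties with parahoric level at $p$ are seldom regular. For the study of their cohomology, and for arithmetic intersection theory, one would like to replace them by semi-stable models. This should be done without changing the generic fiber and, when the group is unramified, without a ramified extension of the base. In this paper we do so for symplectic and unitary groups, in all ranks and at all parahoric levels.

We call a flat scheme over a discrete valuation ring \emph{semi-stable} if it is regular, its generic fiber is smooth, and its special fiber is a reduced divisor with simple normal crossings. The principal case of our result is the following.

\begin{thm}\label{Siegel}
Let $p$ be an odd prime and $g\geq 1$. Let $K=K_pK^p$, where $K_p\subset\GSp_{2g}(\Q_p)$ is any parahoric subgroup and $K^p$ is sufficiently small. Let $\sA_K$ be the corresponding moduli scheme of polarized chains of abelian varieties over $\Z_p$. Then there is a projective morphism $\sA_K^{\rm ss}\to \sA_K$, which is an isomorphism over $\Q_p$, such that $\sA^{\rm ss}_K$ is semi-stable over $\Z_p$.
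\end{thm}

This includes $\Gamma_0(p)$-level, and the moduli of abelian varieties with a polarization of type $(1,\ldots,1,p,\ldots,p)$. Theorem \ref{PEL} extends it to unitary groups of any signature and to restrictions of scalars.

\subsection{} Both statements follow from a result in which abelian varieties play no role. Let $O$ be a discrete valuation ring with perfect residue field of any characteristic. Local models of type A and C are the usual degenerations of Grassmannians and of Lagrangian Grassmannians attached to lattice chains. They are recalled in \S\ref{ssLM}, together with the notion of a local model diagram.

\begin{thm}\label{main}
Let $\sS$ be a quasi-projective $O$-scheme with a local model diagram
\[
\sS\longleftarrow\wti\sS\longrightarrow \prod\nolimits_\nu \Mloc_\nu ,
\]
where the $\Mloc_\nu$ are finitely many local models of type A or C. Then there are two blow-ups
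\[
\sS^{\rm ss}\longrightarrow \sS^\sharp\longrightarrow \sS,
\]
with centers supported in the special fibers, such that $\sS^{\rm ss}$ is semi-stable over $O$.
\end{thm}

\subsection{} He, Pappas and Rapoport \cite{HPR} determined, under tameness and simplicity hypotheses, the short list of local models which are themselves semi-stable. They distinguish this from the question of whether a Shimura variety has \emph{some} semi-stable model, which is the question considered here.

At Iwahori level, semi-stable resolutions were found by de Jong \cite{dJ} for $\GSp_4$, by Genestier \cite{Ge} for $\GSp_6$, and by G\"ortz \cite{G3} for $\GL_4$ and $\GL_5$; see also \cite{Gora}. Faltings treated the Siegel parahoric \cite{F1}, and gave toroidal resolutions for Grassmannians of planes \cite{F2}. For orthogonal Shimura varieties with level given by a vertex lattice, Pappas and Zachos \cite{PZ} constructed regular models whose special fibers have normal crossings and multiplicities one and two. Recently Yang, Zachos and Zhao treated maximal parahoric level for symplectic and even orthogonal groups. In the Siegel case they obtain regular models over $\Z_p$, again with components of multiplicity two \cite{YZZ2}, and semi-stable models over $\Z_p[\sqrt{-p}]$ \cite{YZZ1}.

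All these constructions pull back an equivariant modification of the local model, as proposed in \cite[\S 2]{Pa} and \cite[\S 8.4]{PRS}. Theorem \ref{Siegel} cannot be proved in this way. Already for the paramodular subgroup of $\GSp_4\simeq{\rm GSpin}_5$, which is one of the cases of \cite{PZ}, the local model has no equivariant semi-stable resolution over $\Z_p$ (Remark \ref{noequiv}).

\subsection{} The idea of the proof can be seen in that example. The singularity is $\det(h)=p$, where $h:L\to M$ is a map of bundles of rank two. If $z$ is a nowhere vanishing section of $M$, the blow-up which makes $h(L)+\calO z$ locally free is semi-stable. On a Shimura variety such a section need not exist. We therefore take many general sections $z_1,\ldots,z_m$ of a twist of $M$, and add them to $h(L)$ one at a time.

In general we obtain a long chain of lattices. We blow up so that each of them has elementary divisors, and so that all of these are ordered by divisibility. Once the elementary divisors are prescribed, the chain can be rebuilt by a sequence of choices in open subsets of vector bundles and in torsors under smooth groups. This proves semi-stability when the $z_\alpha$ are independent variables (\S\S\ref{sLM}--\ref{sAux}).

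It remains to specialize the variables to actual sections. The usual Bertini theorem does not apply, because we are in characteristic $p$ and the blow-up is ramified. We show that the ideals which are blown up are preserved by enough vector fields to give a substitute. Poonen's sieve \cite{Po} then handles finite residue fields (\S\ref{sBertini}).

The passage from the Hodge filtration to a lattice in \S\ref{ssLattice} follows Faltings \cite{F1}, \cite{F2}; see also \cite[\S 8]{PRS}. Blowing up ideals of minors is the classical construction of complete collineations \cite{Va}. Ordering monomials by divisibility is the standard way to resolve products and base changes of semi-stable schemes, as in \cite{Ha}.

\subsection{} The model $\sS^{\rm ss}$ depends on choices, and we do not claim that Hecke correspondences extend to it. Our argument uses that every vector is isotropic for an alternating form. It does not decide whether the components of multiplicity two in \cite{PZ} can be avoided for orthogonal groups of higher rank.

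\section{Preliminaries: lattices and elementary divisors}

\subsection{Alternating lattices} Let $\varpi$ be a uniformizer of $O$, $F$ its fraction field and $k$ its residue field. Schemes are of finite type over $O$. We describe $O$-flat schemes by their points with values in $O$-flat schemes. Fiber products of $O$-flat schemes are taken in this category, that is, modulo $\varpi$-torsion. Base change of a flat morphism then has its usual meaning.

Let $R$ be an $O$-flat ring. A \emph{lattice} is a finitely generated $R$-submodule $L$ of a finite projective $R[1/\varpi]$-module $V$ which spans $V$. Its pull-back to an $O$-flat $R$-algebra is the span of its image. A \emph{type} is a sequence $d=(d_1,\ldots,d_n)$ in $R$ with $d_1\mid d_2\mid\cdots\mid d_n$ and with $d_n$ dividing a power of $\varpi$.

Suppose that $V$ has rank $2n$ and carries a perfect alternating form $\psi$ with $\psi(L,L)\subset R$. We write $L^\vee$ for the dual of $L$ in $V$. Let $P_j(L)$ be the ideal generated by the Pfaffians of the Gram matrices of $2j$ elements of $L$. It suffices to take these elements from a set of generators, so $P_j$ commutes with pull-back. We say that $L$ \emph{has type} $d$ if $P_j(L)=(d_1\cdots d_j)$ for $j\leq n$. An example is the orthogonal sum $\lan d\ran$ of $n$ planes $Rx_s\oplus Ry_s$ with $\psi(x_s,y_s)=d_s$.

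\begin{lemma}\label{diag}
Suppose that $R$ is local.

a) If all $P_j(L)$ are invertible, then $L\simeq\lan d\ran$ for a type $d$.

b) Suppose that $\pi L^\vee\subset L$, where $\pi$ is a power of $\varpi$, and let $N=\lan\pi,\ldots,\pi\ran$. Then $L\perp N$ has a type if and only if $L$ has one. If $L$ has type $d$, then $L\perp N$ has type $(d,\pi,\ldots,\pi)$.
\end{lemma}

\begin{proof}
a) The ideal $P_1(L)$ is generated by a value $d_1=\psi(x,y)$. The plane spanned by $x,y$ splits off, with orthogonal complement $L'$. Since $P_j(L')\subset d_1P_{j-1}(L')$, we have $P_j(L)=d_1P_{j-1}(L')$. Now use induction.

b) If $L$ has type $d$, then $d_n\mid\pi$, and the last assertion follows. Conversely, if $L\perp N$ has a type, then $L$ is free. If $L\neq0$, the inclusion $\pi L^\vee\subset L$ gives $\pi\in P_1(L)$, so $P_1(L)=P_1(L\perp N)$. Hence the plane in (a) can be chosen inside $L$. Its complement in $L$ satisfies the same hypotheses, and we continue.
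\end{proof}

Similarly, a map $\phi$ from a projective module of rank $n$ to a projective module \emph{has type} $d$ if its ideal $I_j(\phi)$ of $j\times j$ minors is $(d_1\cdots d_j)$ for $j\le n$. By row and column operations, this holds if and only if $\phi$ is locally ${\rm diag}(d)$ followed by a split injection. If the $I_j(\phi)$ are invertible and contain a power of $\varpi$, then $\phi$ locally has a type.

\subsection{Ordering elementary divisors} A \emph{system} on an $O$-flat scheme $X$ is a finite collection of sequences of ideals $\calO_X=P_0\supset P_1\supset\cdots\supset P_n$, all containing a power of $\varpi$. We always include the sequence $(\calO_X,\calO_X)$. If the $P_j$ are invertible, we call the ideals $P_jP_{j-1}^{-1}$ the \emph{elementary divisors}. The system is \emph{ordered} if, in addition, the products of elementary divisors with powers of $\varpi$ are totally ordered by inclusion in each local ring.

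Equivalently, the ideals $P_j$ and $\varpi^uP_jP'_{l-1}+P_{j-1}P'_l$ are invertible, for all sequences $P$, $P'$ of the system and all $u\geq 0$. Only finitely many $u$ matter. Let
\[
X^\sharp\longrightarrow X
\]
be the blow-up of the product of these ideals. It is the universal $O$-flat scheme over $X$ on which the system is ordered.

For $\ell\geq0$ put
\[
T=T_\ell=\Spec O[t_0,\ldots,t_\ell]/(t_0\cdots t_\ell-\varpi).
\]
The torus $\bbT=\{(\lambda_0,\ldots,\lambda_\ell)\mid \prod\lambda_i=1\}$ acts on $T$. By a \emph{monomial} we mean one of the functions $\varpi^ut_1\cdots t_s$, with $u\geq0$ and $0\leq s\leq\ell$. Monomials are totally ordered by divisibility.

A \emph{marking} $\tau$ of a system assigns a monomial $d_j$ to each term $P_j$, $j\geq1$, of each sequence. Let $X_\tau$ be the universal $O$-flat scheme over $X\times_OT$ on which $P_j=(d_1\cdots d_j)$ for all terms. It is open in the blow-up of the product of the ideals $P_j+(d_1\cdots d_j)$, and it maps to $X^\sharp$. Both $X^\sharp$ and $X_\tau$ commute with flat base change in $X$.

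\begin{lemma}\label{marking}
Let $x$ be a closed point of the special fiber of $X^\sharp$. There are a marking $\tau$, a neighborhood $U$ of $x$, and a morphism $t:U\to T$ sending $x$ to the origin, with the following properties.

a) The inverse image of $U$ in $X_\tau$ is $U\times\bbT$, mapping to $T$ by $(u,\lambda)\mapsto\lambda\cdot t(u)$.

b) If one monomial divides another in $\calO_{U,x}$, then it does so on $T$.

c) If $X_\tau$ is smooth over $T$, then $t_0,\ldots,t_\ell$ are part of a regular system of parameters of $\calO_{U,x}$.
\end{lemma}

We call $\tau$ the \emph{marking of $x$}.

\begin{proof}
At $x$, each elementary divisor has a generator $\varpi^uc$, where $c\mid\varpi$ and $\varpi/c$ is not a unit. Up to units, the distinct elements $c$ form a chain $1=c_0\mid c_1\mid\cdots\mid c_\ell$. Put $t_s=c_s/c_{s-1}$ and $t_0=\varpi/c_\ell$. This defines $t$ and $\tau$. The $t_s$ vanish at $x$, which gives (b). Every $c_s$ occurs in the marking, so any other choice of the $t_s$, on an $O$-flat scheme over $U$, differs from this one by units with product $1$. This is (a). Part (c) follows from (a) by descent along $U\times\bbT\to U$.
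\end{proof}

\subsection{Two smooth schemes} In this paragraph $d$ and $d'$ are types of length $n$ consisting of monomials, and $L=\lan d\ran$. Functors are defined on $O$-flat $T$-schemes.

\begin{lemma}\label{aut}
The isometries of $L$ are represented by a smooth affine group scheme $\calA_d$ over $T$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of endomorphisms of $L$ which preserve $L^\vee$. The map $f\mapsto\psi(f\cdot,\cdot)$ identifies $\mathcal R$ with the bilinear forms whose block $(s,s')$ is divisible by $d_{\max(s,s')}$. Thus $\mathcal R$ is an affine space over $T$, and so is the subfunctor ${\rm Alt}$ of alternating forms. The morphism $\mathcal R^\times\to{\rm Alt}$, $f\mapsto\psi(f\cdot,f\cdot)$, is equivariant under right translation. Its differential at $1$ is $b\mapsto b-b^t$, which is surjective on every fiber. Hence the morphism is smooth. Its fiber over $\psi$ is $\calA_d$.
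\end{proof}

For $z\in L^\vee$ the form is still integral on $L+Rz$, because $\psi(z,z)=0$.

\begin{lemma}\label{add}
The vectors $z\in L^\vee$ for which $L+Rz$ has type $d'$ are represented by an open subscheme of $\bbA^{2n}_T$.
\end{lemma}

\begin{proof}
The $2n$ elements $\psi(z,x_s)$, $\psi(z,y_s)$ are coordinates on $L^\vee$. Let $\fw_s$ be the ideal generated by the $s$-th pair. A non-zero Pfaffian in the generators of $L+Rz$ involves either $j$ whole planes, or $z$, one vector of one plane, and $j-1$ other planes. Therefore
\[
P_j(L+Rz)=d_1\cdots d_{j-1}\fu_j,\qquad
\fu_j=(d_j)+\sum_{s\geq j}\fw_s+\sum_{s<j}\frac{d_j}{d_s}\,\fw_s .
\]
The type is $d'$ exactly when $\fu_j=(u_j)$ for all $j$, where $u_j=d'_1\cdots d'_j/(d_1\cdots d_{j-1})$.

We have $d_1\in\fu_1$ and $(d_{j+1}/d_j)\fu_j\subset\fu_{j+1}\subset\fu_j$. So the equalities $\fu_j=(u_j)$ force
\[
d'_1\mid d_1\mid d'_2\mid d_2\mid\cdots\mid d'_n\mid d_n .
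\]
Since any two monomials are comparable, these relations define an open subscheme of $T$, to which we restrict. There the $u_j$ are regular functions. We have $u_j\mid d_j$, $u_j\mid u_s$ for $s\geq j$, and $u_j\mid (d_j/d_s)u_s$ for $s<j$. Hence $\fu_j\subset(u_j)$ for all $j$ if and only if $\fw_s\subset(u_s)$ for all $s$. Such vectors $z$ form an affine space, with coordinates $\psi(z,x_s)/u_s$, $\psi(z,y_s)/u_s$. The remaining conditions $u_j^{-1}\fu_j=(1)$ are open.
\end{proof}

\section{Local models and the first blow-up}\label{sLM}

\subsection{Local models}\label{ssLM} Let $\pi$ be a positive power of $\varpi$, let $I\subset\{0,\ldots,g\}$ be non-empty, and put $a=\min I$, $b=\max I$. We consider two cases.
\smallskip

Type A. We take $V=F^g$ and an integer $0\leq r\leq g$. We assume $a=0$ and $b=g$, which is no restriction on a periodic lattice chain.
\smallskip

Type C. We take $V=F^{2g}$ and $r=g$. The alternating form $\psi$ is antidiagonal in the standard basis, with $\psi(e_i,e_{2g+1-i})=1$ for $i\leq g$.
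\smallskip

In both cases $\La_i$ is the lattice with basis $\pi^{-1}e_1,\ldots,\pi^{-1}e_i,e_{i+1},e_{i+2},\ldots$. The local model $\Mloc$ is the closure in $\prod_{i\in I}{\rm Gr}(r,\La_i)$ of the variety of $r$-dimensional subspaces of $V$, which in type C are required to be isotropic. For $O$-flat $R$, its $R$-points are the (isotropic) direct summands $\calF_F\subset V_R$ of rank $r$ such that the image of each $\La_{i,R}$ in $V_R/\calF_F$ is projective.

\begin{Definition}
Consider finitely many such data, indexed by $\nu$. Let $\calG$ be a smooth affine $O$-group scheme with connected special fiber, which acts on each lattice chain, by similitudes in type C. A \emph{local model diagram} for $\sS$ consists of a $\calG$-torsor $\wti\sS\to\sS$ and a smooth $\calG$-equivariant morphism $\wti\sS\to\prod_\nu\Mloc_\nu$.
\end{Definition}

Such an $\sS$ is $O$-flat and has smooth generic fiber.

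\subsection{Passage to a lattice}\label{ssLattice} In type A put $\La=M=\La_0$ and $N=0$. In type C put
\[
\La=\La_a^\vee=M\perp N,
\]
where $M$ has basis $e_{a+1},\ldots,e_{2g-a}$. Thus $M$ is self-dual of rank $2n$, with $n=g-a$, and $N\simeq\lan\pi,\ldots,\pi\ran$. In both cases let $E_i\subset M$ be spanned by $e_{a+1},\ldots,e_i$. It is isotropic in type C. We have
\[
\pi\La_a=\pi M\oplus N,\qquad \pi\La_i=\pi\La_a+E_i\subset\La\quad(i\in I).
\]

We now work over an $O$-flat ring $R$ and omit it from the notation. To an (isotropic) direct summand $\calF\subset\La$ of rank $r$ we attach the lattice
\[
L^+=\pi\La_a+\calF=L\oplus N,\qquad \pi M\subset L\subset M .
\]
A point of $\Mloc$ gives such a summand, namely $\calF_F\cap\La$. In type C this is the annihilator of $\calF_F\cap\La_a$.

\begin{lemma}\label{lattice}
a) The lattice $L$ is projective. In type A, $M/L$ is projective of rank $g-r$ over $R/\pi$. In type C, $\pi^{-1}\psi$ is perfect on $L$.

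b) Conversely, let $\pi M\subset L\subset M$ have these properties. The $\calF$ which give rise to $L$ are the (isotropic) direct summands of $L^+=L\oplus N$ of rank $r$ which surject onto $L^+/\pi\La_a$. They form a smooth $R$-scheme.

c) If $L+E_i$ is projective for all $i\in I$, then $\calF$ comes from a point of $\Mloc$.
\end{lemma}

\begin{proof}
Since $\calF$ is a direct summand of $\La$, it is one of $\pi\La_i+\calF=(L+E_i)\oplus N$. The quotient is the image of $\pi\La_i$ in $V/\calF_F$. This proves (c).

Part (a) is clear in type A. In type C, the form identifies $\La_a$ with the linear dual $\La^*$, so $L^+/\calF=\pi\calF^*$. Hence $L^+$ is projective. The form $\pi^{-1}\psi$ is integral on $L^+$, vanishes on $\calF$, and pairs $\calF$ perfectly with $L^+/\calF$. So it is perfect on $L^+$, and therefore on $L$.

The summands in (b) form an open subscheme of a (Lagrangian) Grassmannian. We must check that they are direct summands of $\La$. In type A, $\calF/\pi\calF$ maps isomorphically onto the direct summand $L/\pi M$ of $M/\pi M$. So $\calF\to M$ is injective on all fibers. In type C, the map $\pi^{-1}L^+\to\calF^*$ is surjective and kills $\pi^{-1}\calF$. So $\La^*=\La_a\to\calF^*$ is surjective.
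\end{proof}

\subsection{The first system} For $i\in I$ let $\phi_i:E_i\to\pi^{-1}L$ be the inclusion. The \emph{first system} on $\Mloc$ consists of the sequences $(I_j(\phi_i))_{0\le j\leq i-a}$.

The composite of $\phi_i$ with $\pi:\pi^{-1}L\to M$ and the projection $M\to E_i$ is multiplication by $\pi$. Thus the rows of $\pi\cdot{\rm id}$ are combinations of the rows of $\phi_i$, and
\begin{equation}\label{piI}
\pi I_{j-1}(\phi_i)\subset I_j(\phi_i)\qquad(j\leq i-a).
\end{equation}
Now $\pi\La_i$ is generated by $E_i$ and by elements of $L^+$. By (\ref{piI}), $I_j(\phi_i)$ is therefore also the ideal of $j\times j$ minors of $\pi\La_i\to\pi^{-1}L^+$. This shows that the first system is $\calG$-invariant. In a local model diagram, the first systems of all factors descend to a system on $\sS$. This defines $\sS^\sharp$.

A marking $\tau$ of the first system gives a sequence of monomials $\delta^{(i)}$ for each $i\in I$. We call $\tau$ \emph{admissible} if each $\delta^{(i)}$ is a type whose terms divide $\pi$ and if, in type A, $\delta^{(g)}=(1^{g-r},\pi^r)$. By (\ref{piI}) and Lemma \ref{marking}(b), the marking of a point is admissible.

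Fix an admissible $\tau$. On $\Mloc_\tau$ the module $Q_i=(E_i)_F\cap\pi^{-1}L$ is a direct summand of $\pi^{-1}L$, and $E_i\to Q_i$ is locally ${\rm diag}(\delta^{(i)})$. In type C, a basis of the isotropic summand $Q_b$ extends locally to a symplectic basis. Hence $L+E_b$ has type
\[
d=(\delta^{(b)},\pi,\ldots,\pi).
\]
In type C let $Y$ be the $O$-flat $T$-scheme of maps $h:\lan d\ran\to M$ which respect the forms. In type A put $Y=T$.

\begin{prop}\label{first}
There is a $T$-scheme $\wti{\rm M}_\tau$ with smooth $T$-morphisms
\[
\Mloc_\tau\longleftarrow\wti{\rm M}_\tau\longrightarrow Y,
\]
of which the left one has sections Zariski locally. In type C there is an element $\gamma\in\Sp(M)$ over $\wti{\rm M}_\tau$ with $\gamma(L+E_b)={\rm Im}(h)$.
\end{prop}

\begin{proof}
We begin with an observation. Let $\delta$, $\delta'$ be sequences of monomials. The pairs of matrices $(u,v)$ with
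\begin{equation}\label{uv}
{\rm diag}(\delta')\,u=v\,{\rm diag}(\delta)
\end{equation}
form an affine space over $T$. Indeed, the equations are $\delta'_su_{ss'}=v_{ss'}\delta_{s'}$, and one of the two monomials divides the other. In particular, the automorphisms of the map ${\rm diag}(\delta)$ form a smooth group scheme.

Let $\wti{\rm M}_\tau$ classify a point of $\Mloc_\tau$ together with
\begin{itemize}
\item a basis of $L$, symplectic for $\pi^{-1}\psi$ in type C;
\item for each $i\in I$, bases of $E_i$ and $Q_i$ in which $\phi_i$ is ${\rm diag}(\delta^{(i)})$;
\item in type C, an isometry $\iota:\lan d\ran\to L+E_b$ and an arbitrary $\gamma\in\Sp(M)$.
\end{itemize}
Each of these choices is a Zariski locally trivial torsor under a smooth group. In type C we map to $Y$ by $h=\gamma\iota$.

To see that $\wti{\rm M}_\tau$ is smooth over $Y$, we choose the same data in a different order. Start from $T$ and the free module $L$ with its standard basis.
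\begin{itemize}
\item[1)] For each $i$ take free modules $E'_i$, $Q_i$ of rank $i-a$, with the map ${\rm diag}(\delta^{(i)})$ between them. For consecutive $i<i'$ in $I$, choose split injections $u:E'_i\to E'_{i'}$ and $v:Q_i\to Q_{i'}$ which satisfy (\ref{uv}).
\item[2)] Choose a split injection $Q_b\to\pi^{-1}L$, with isotropic image in type C. The $E'_i$ become submodules of $\pi^{-1}L$, and each $L+E'_i$ is projective.
\item[3A)] In type A, choose an isomorphism $E'_g\to M$ which carries each $E'_i$ to $E_i$. This embeds $L$ in $M$.
\item[3C)] In type C, choose an isometry $\iota:\lan d\ran\to L+E'_b$. Then choose a point $h$ of $Y$, subject to the open condition that $h\iota^{-1}:E'_b\to M$ is a split injection. Then choose $\gamma\in\Sp(M)$ with $\gamma(E_i)=h\iota^{-1}(E'_i)$ for all $i$. Embed $L$ in $M$ by $\gamma^{-1}h\iota^{-1}$.
\item[4)] Choose $\calF$ as in Lemma \ref{lattice}(b).
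\end{itemize}
By Lemma \ref{lattice}, these data are equivalent to a point of $\wti{\rm M}_\tau$. Every choice other than that of $h$ is made in an open subscheme of an affine space, in a torsor under a smooth group, in a scheme of (isotropic) frames, or in an open subscheme of a Grassmannian. Hence $\wti{\rm M}_\tau\to Y$ is smooth.
\end{proof}

\begin{Remark}\label{noequiv}
If all factors have type A, the proposition and Lemma \ref{marking} already show that $\sS^\sharp$ is semi-stable. In type C no equivariant construction can suffice.

Take $g=2$, $I=\{1\}$ and $\pi=\varpi$. Then $Y$ is the scheme $\det(h)=\varpi$ of $2\times2$ matrices. So $\Mloc$ is regular, and $\varpi\in\mathfrak m_*^2$ at the unique singular point $*$ of the special fiber. The rest of the special fiber is one orbit of the parahoric group scheme. An equivariant proper modification, trivial on the generic fiber, is thus an isomorphism away from $*$. If it is regular and is not an isomorphism, then by purity it has an exceptional divisor over $*$. Along this divisor $\varpi$ vanishes to order at least two.
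\end{Remark}

\section{Auxiliary vectors}\label{sAux}

\subsection{Completing a lattice}\label{ssZ} We keep an admissible marking $\tau$. In type C fix $m\geq2n$, and let $Z\subset Y\times M^m$ be the open subscheme of those $(h,z_1,\ldots,z_m)$ for which
\[
\eta=(h,z_1,\ldots,z_m):\lan d\ran\oplus\calO^m\longrightarrow M
\]
is surjective. On $Z$ we have the lattices $L_\alpha={\rm Im}(h)+\calO z_1+\cdots+\calO z_\alpha$. They satisfy $\pi L_\alpha^\vee\subset L_\alpha$, since $d_n\mid\pi$. In type A we put $Z=T$.

\begin{prop}\label{second}
In type C, let $d^{(1)},\ldots,d^{(m)}$ be types consisting of monomials, with $d^{(m)}=(1,\ldots,1)$. The universal $O$-flat $Z$-scheme on which each $L_\alpha$ has type $d^{(\alpha)}$ is smooth over $T$.
\end{prop}

\begin{proof}
By Lemmas \ref{diag} and \ref{aut}, choosing isometries $L_\alpha\simeq\lan d^{(\alpha)}\ran$ for $0<\alpha<m$ gives a smooth surjective cover. This cover can be built from $T$ as follows. Choose $z_1\in\lan d\ran^\vee$ such that $\lan d\ran+\calO z_1$ has type $d^{(1)}$. Choose an isometry of this lattice with $\lan d^{(1)}\ran$. Then choose $z_2\in\lan d^{(1)}\ran^\vee$ in the same way, and so on. At the last step choose an isometry with $M$. The map $h$ is the composite of all the inclusions. Each step is smooth, by Lemmas \ref{add} and \ref{aut}.
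\end{proof}

\subsection{Vector fields} Let $X$ be an $O$-flat scheme with a finite set of ideals. Let $\Theta$ be the coherent sheaf of $O$-derivations which preserve each of them. For $y\in X(\bar k)$ let $\Theta(y)\subset T_yX_{\bar k}$ be the span of the values of $\Theta$ at $y$. Borrowing a term of K.~Saito \cite{Sa}, we call $X$ \emph{holonomic} if for every $\rho$
\[
\dim\,\{y\in X(\bar k)\mid\dim\Theta(y)\leq\rho\}\leq\rho .
\]

Let $f:X'\to X$ be smooth, and give $X'$ the pulled back ideals. Then
\begin{equation}\label{pull}
\Theta(y')=df^{-1}\big(\Theta(f(y'))\big).
\end{equation}
Indeed, $\Theta$ commutes with \'etale base change. For $X'=X\times\bbA^1$ one expands a derivation in powers of the new variable. Hence $X'$ is holonomic if $X$ is, and the converse holds if $f$ is surjective.

Now take finitely many data with admissible markings over the same $T$. Let $\bZ$ be the fiber product over $T$ of the schemes $Z_\nu$. We equip it with the ideals $(t_i)$ and with the ideals $P_j(L_\alpha)$ of all factors of type C.

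Two groups act on $\bZ$ and preserve these ideals. The first is $\bbT$. An element $\lambda$ acts on $T$ as before and multiplies $h(x_s)$ by $d_s(\lambda t)/d_s(t)$. The second is the smooth $T$-group scheme
\[
\calH=\prod\nolimits_\nu\big(\calB_\nu\times\Sp(M_\nu)\big),
\]
where $\nu$ runs over the factors of type C. Here $\calB$ is the group of automorphisms of $\lan d\ran\oplus\calO^m$ which preserve each $\lan d\ran\oplus\calO^\alpha$ and act on $\lan d\ran$ through $\calA_d$. The group $\calH$ acts by composition with $\eta$.

\begin{lemma}\label{orbits}
Let $K$ be a field containing $\bar k$. Every $K$-point of $\bZ$ is conjugate under $\bbT(K)$ to a point over some $t\in\{0,1\}^{\ell+1}$. Every $K$-point over such a $t$ is conjugate under $\calH_t(K)$ to a $\bar k$-point.
\end{lemma}

\begin{proof}
The first claim holds because at least one $t_i$ vanishes. For the second it is enough to consider one factor.

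Group the planes of $\lan d\ran$ into blocks, putting $s<s'$ in the same block when $d_{s'}/d_s$ is non-zero at $t$. Each block $\beta$ carries a symplectic form $\psi_\beta$, the reduction of $d_s^{-1}\psi$ for $s\in\beta$. Give $W=\lan d\ran_K\oplus K^m$ the flag whose successive quotients are the blocks, starting with the one containing the $n$-th plane, and then the $m$ coordinate lines. Let $P\subset\GL(W)$ be its stabilizer, and let $P'\subset P$ be the subgroup preserving all $\psi_\beta$.

The image of $\calB_t(K)$ contains $P'(K)$. To see this, let $x$, $y$ be basis vectors from the planes $s<s'$. Then $\calA_d$ contains the one-parameter groups
\[
v\mapsto v+c\,d_s^{-1}\psi(v,x)x,\qquad
v\mapsto v+c\,d_s^{-1}\big(\psi(v,x)y+\psi(v,y)x\big),
\]
the first of which is defined for every plane. At $t$ they give the root subgroups of the symplectic groups of the blocks, and all the elementary matrices in $P$ between different blocks. On $\calO^m$ the group $\calB$ is restricted only by the flag.

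Put $B=\eta^*\psi$. We claim that the tuple $(B,(\psi_\beta))$ is $P(K)$-conjugate to one defined over $\bar k$. By symmetric row and column operations, any alternating form on a space with a flag has a \emph{matching basis}. This is a basis adapted to the flag in which each vector pairs non-trivially with at most one other, its partner, and the value is $\pm1$. Choose one for $B$.

If some $d_s$ is non-zero at $t$, then on its block $\psi_\beta$ is induced by $B$, and so is already defined over $\bar k$. Let $\beta$ be any other block. The partners of its basis vectors lie outside $\lan d\ran_K$. Order these basis vectors by putting the unmatched ones first, and then the others in the reverse of the order of their partners.

Every triangular change of this ordered basis extends to an element of $P(K)$ which fixes $B$ and acts trivially on the other blocks. A rescaling is compensated by rescaling the partner. Suppose we replace $x$ by $x+cx'$, where $x'$ precedes $x$. If $x'$ is unmatched, nothing else has to change. Otherwise the partner $w'$ of $x'$ comes after the partner $w$ of $x$. With signs chosen so that $B(x,w)=B(x',w')$, we replace $w'$ by $w'-cw$. By such changes we make the basis of each block a matching basis for $\psi_\beta$. This proves the claim.

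The group $P(\bar k)$ is transitive on tuples of symplectic forms on the blocks. So after acting by $P'(K)$ we may assume that $B$ is defined over $\bar k$. Since $\eta$ is surjective, it induces an isometry $W/{\rm rad}(B)\to M_K$. Composing with an element of $\Sp(M)(K)$ makes it defined over $\bar k$.
\end{proof}

\begin{prop}\label{holo}
a) The scheme $\bZ$ is holonomic.

b) Suppose that $k$ is finite. Let $h$ be a point of $\prod_\nu Y_\nu$ over the origin of $T$, with values in a finite extension $k'$ of $k$. Then the fiber $\bZ_h$ has a $k'$-point $y$ with $T_y\bZ_h\subset\Theta(y)$.
\end{prop}

\begin{proof}
Since $\calH$ and $\bbT$ are smooth, their $\bar k$-points and Lie algebra elements extend to \'etale local sections. Thus these points preserve the spaces $\Theta(y)$, and the Lie algebras map into them.

Let $C\subset\bZ_{\bar k}$ be an irreducible subvariety, and apply Lemma \ref{orbits} to its generic point. On a dense open subset, the inclusion of $C$ factors through a morphism
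\[
\bbT_{\bar k}\times\calH_t\longrightarrow\bZ_{\bar k},\qquad(\lambda,f)\longmapsto\lambda\cdot f\cdot y_0 .
\]
The differential of this morphism takes values in $\Theta$. Hence $T_yC\subset\Theta(y)$ for general $y\in C$. Taking for $C$ a component of $\{\dim\Theta(y)\leq\rho\}$ gives (a).

For (b) take $C=\bZ_h$, which is a non-empty open subset of an affine space. By the second part of Lemma \ref{orbits}, the stabilizer of $h$ in $\calH$ has a dense orbit $\Omega$ in $C$. We have $T_yC\subset\Theta(y)$ at a general point of $\Omega$, hence at every point. The orbit $\Omega$ is defined over $k'$. It is irreducible, so it is homogeneous under the reduced identity component of the stabilizer. By Lang's theorem it has a $k'$-point.
\end{proof}

\section{A Bertini theorem and the second blow-up}\label{sBertini}

\subsection{The universal family} Let $\sS$ be as in Theorem \ref{main}, and choose an immersion $\sS^\sharp\subset\bbP^w_O$. For each factor of type C, twisting $\La$ by the torsor gives a vector bundle $\calV_\nu$ on $\sS^\sharp$. Fix $m\geq\dim\sS^\sharp_k+\max_\nu{\rm rank}\,\calV_\nu$ and a surjection
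\[
\calO(-D_0)^c\longrightarrow\bigoplus\nolimits_\nu\calV_\nu^m .
\]

For $D\geq1$ let $\bbV\to\sS^\sharp$ be the total space of $\calO(D)^c$. On $\bbV$, each $\calV_\nu(D_0+D)$ has tautological sections $z_1,\ldots,z_m$. Trivializing the twist locally, we get well-defined lattices
\[
L_\alpha^+=L^++\pi\La_b+\calO z_1+\cdots+\calO z_\alpha\subset\calV_\nu .
\]
We equip $\bbV$ with the system formed by the first systems and by the sequences $(P_j(L_\alpha^+))_j$, for all $\nu$ and $\alpha$. Let $\bbV^\circ\subset\bbV$ be the open subscheme on which $L_m^+=\calV_\nu$ for all $\nu$. It contains the generic fiber.

The $m$-tuples which fail to span a vector space of dimension $2g$ have codimension $m-2g+1$. By the choice of $m$,
\begin{equation}\label{small}
\dim(\bbV\setminus\bbV^\circ)<c .
\end{equation}
Over a standard chart $\bbA^w\subset\bbP^w$ we have $\bbV=(\sS^\sharp\cap\bbA^w)\times\bbA^c$, and none of the above depends on $D$.

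\begin{prop}\label{universal}
a) The scheme $(\bbV^\circ)^\sharp$ is semi-stable.

b) The scheme $\bbV^\circ$ is holonomic, for the ideals of its system.

c) Suppose that $k$ is finite and let $x$ be a closed point of $\sS^\sharp_k$. Then the fiber $\bbV^\circ_x$ has a $k(x)$-point $y$ with $T_y\bbV_x\subset\Theta(y)$.
\end{prop}

\begin{proof}
We may work over a standard chart. For an admissible marking $\tau$ of the first systems, let $\wti\sS_\tau$ be the pull-back of $\wti\sS$ to the fiber product over $T$ of the $\wti{\rm M}_{\nu,\tau}$. By Proposition \ref{first}, it is smooth and surjective over $\sS_\tau$, and smooth over the fiber product of the $Y_\nu$.

Put $\wti\bbV=\bbV^\circ\times_{\sS^\sharp}\wti\sS_\tau$. Over it $\calV_\nu=M\perp N$. Sending $z_\alpha$ to $\gamma({\rm pr}_M\,z_\alpha)$ is a surjection of vector bundles, so it gives a smooth morphism
\begin{equation}\label{toZ}
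\wti\bbV\longrightarrow\bZ,\qquad\hbox{with}\quad L_\alpha^+=\gamma^{-1}L_\alpha\perp N .
\end{equation}

a) Let $\sigma$ be the marking of a closed point of the special fiber of $(\bbV^\circ)^\sharp$. Its restriction $\tau$ to the first systems is admissible. By Lemmas \ref{diag}(b) and \ref{marking}(b), $\sigma$ assigns to $L^+_\alpha$ a type $(d^{(\alpha)},\pi,\ldots,\pi)$, with $d^{(m)}=(1,\ldots,1)$. Imposing this type on $L_\alpha^+$ is the same as imposing $d^{(\alpha)}$ on $L_\alpha$. By (\ref{toZ}) and Proposition \ref{second}, the smooth cover $\bbV^\circ_\sigma\times_{\sS_\tau}\wti\sS_\tau$ of $\bbV^\circ_\sigma$ is smooth over $T$. Now apply Lemma \ref{marking}(c).

b) Let $\tau$ be the marking of a closed point $x$ of $\sS^\sharp_k$. By Lemma \ref{marking}(a), $\wti\bbV\to\bbV^\circ$ is smooth and surjective over a neighborhood of $x$. On $\wti\bbV$ the ideals of the system are sums of products of the ideals $(t_i)$ and $P_j(L_\alpha)$. So they are preserved by any derivation which preserves the latter. The claim follows from Proposition \ref{holo}(a) and (\ref{pull}).

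c) The torsor $\wti\sS$ has a $k(x)$-point over $x$ by Lang's theorem. By Proposition \ref{first}, so does $\wti\sS_\tau$. It lies over the origin of $T$. The map (\ref{toZ}) is linear and surjective on fibers, so the claim follows from Proposition \ref{holo}(b) and (\ref{pull}).
\end{proof}

\subsection{Transverse sections} A $c$-tuple $f$ of forms of degree $D$ over $O$ defines a section of $\bbV\to\sS^\sharp$. We say that $f$ is \emph{transverse} at $x\in\sS^\sharp(\bar k)$ if $y=f(x)$ lies in $\bbV^\circ$ and $\Theta(y)$ surjects onto the normal space of the section. In a standard chart, the second condition says that
\begin{equation}\label{trans}
\Theta(y)\longrightarrow\bar k^c,\qquad(\dot x,\dot y)\longmapsto\dot y-A\dot x,
\end{equation}
is surjective, where $A$ is the Jacobian matrix of $f$ at $x$.

\begin{prop}\label{bertini}
For some $D$ there is an $f$ which is transverse at every point of $\sS^\sharp(\bar k)$.
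\end{prop}

\begin{proof}
The condition depends only on $f$ modulo $\varpi$, so we work over $k$. Fix a standard chart and put $J=c(w+1)$. The section fails to be transverse at $x$ exactly when its jet $(x,f(x),A)$ lies in a certain constructible subset $\fB\subset\bbA^w\times\bbA^J$, which is independent of $D$. We first show that
\begin{equation}\label{dimB}
\dim\fB<J .
\end{equation}

By (\ref{small}), the jets whose value is outside $\bbV^\circ$ satisfy this bound. Let $y\in\bbV^\circ(\bar k)$, let $\rho=\dim\Theta(y)$, and let $\kappa$ be the dimension of the subspace $\{\dot x=0\}$ of $\Theta(y)$. If (\ref{trans}) is not surjective, its image is killed by a non-zero linear form $\xi$. This form kills the subspace just mentioned, so it varies in a projective space of dimension $c-\kappa-1$. Each $\xi$ imposes $\rho-\kappa$ independent linear conditions on $A$. Thus the bad matrices $A$ have codimension at least $\rho-c+1$. By Proposition \ref{universal}(b), the points $y$ with a given $\rho$ have dimension at most $\rho$. This proves (\ref{dimB}).

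If $k$ is infinite, take $D=1$. For each $x$, a tuple of affine linear functions is determined by its jet at $x$. By (\ref{dimB}) the bad tuples are not dense in $\bbA^J$, and we are done.

Now let $k=\mathbb F_q$, of characteristic $p$. We follow the sieve of \cite{Po}. Choose $f$ uniformly at random, and let $D\to\infty$. For a closed point $x$ of $\sS^\sharp_k$ let $\epsilon_x$ be the proportion of bad jets in $k(x)^J$. Proposition \ref{universal}(c) gives $\epsilon_x<1$. By (\ref{dimB}), the sum of the $\epsilon_x$ over the points of degree $e$ is at most a constant times $q^{-e}$. Hence $\prod_x(1-\epsilon_x)>0$.

The jets of $f$ at a fixed finite set of points are independent and uniformly distributed for large $D$. The jet at a single point of degree at most $D/(w+1)$ is uniformly distributed \cite[Lemma 2.1]{Po}. So the probability that $f$ is transverse at all points of degree at most $D/(w+1)$ tends to $\prod_x(1-\epsilon_x)$. It remains to show that the probability of a failure at a point of larger degree tends to $0$.

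In a standard chart, write the random tuple as
\[
f=f_0+G_0^p+x_1G_1^p+\cdots+x_wG_w^p ,
\]
with powers taken entrywise. Here $f_0$ and the $G_i$ are independent random $c$-tuples, of degrees at most $D$ and $D'=\lfloor(D-1)/p\rfloor$ respectively. Fix $f_0$, and denote the $J$ entries of the $G_i$ by $g_1,\ldots,g_J$. The jet of $f$ at $x$ is the image of $(x,g_1(x),\ldots,g_J(x))$ under a finite endomorphism of $\bbA^w\times\bbA^J$. Let $\fB_0$ be the inverse image of the closure of $\fB$. It has dimension less than $J$.

Let $y_1,\ldots,y_J$ be the coordinates on $\bbA^J$, and let $\fB_\alpha$ be the intersection of $\fB_{\alpha-1}$ with the hypersurface $y_\alpha=g_\alpha(x)$. These sets are defined by equations of degree at most a constant times $D$. By B\'ezout's theorem, the number of their irreducible components is bounded by a polynomial in $D$.

Call a component \emph{relevant} if it has a point over a closed point $x$ of degree greater than $D/(w+1)$. If a relevant component of $\fB_{\alpha-1}$ lies in the next hypersurface, then $g_\alpha$ takes a prescribed value at such an $x$. By \cite[Lemma 2.5]{Po} this has probability at most $q^{-\min(D',\,D/(w+1))}$. So, with probability tending to $1$, the maximal dimension of a relevant component drops at every step. In that event $\fB_J$ has no relevant component, and $f$ is transverse at all points of degree greater than $D/(w+1)$.
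\end{proof}

\subsection{Proof of Theorem \ref{main}} Take $f$ as in Proposition \ref{bertini}. It is a section of $\bbV^\circ\to\sS^\sharp$. Let $\sS^{\rm ss}$ be the scheme-theoretic inverse image of this section in $(\bbV^\circ)^\sharp$. It is projective over $\sS^\sharp$ and has the same generic fiber.

To check semi-stability we may replace $O$ by its strict henselization. Let $y'$ be a closed point of the special fiber of $\sS^{\rm ss}$, with image $y\in\bbV^\circ$. By Proposition \ref{universal}(a) and its proof, the local ring of $(\bbV^\circ)^\sharp$ at $y'$ is regular. Moreover $\varpi=t_0\cdots t_\ell$, where the $t_i$ are the functions of Lemma \ref{marking}, and they are part of a regular system of parameters.

The subscheme $\sS^{\rm ss}$ is cut out by the $c$ functions $F_j=y_j-f_j(x)$. By transversality there are sections $\theta_1,\ldots,\theta_c$ of $\Theta$ near $y$ such that $\det(\theta_iF_j)$ is a unit. The $\theta_i$ preserve the ideal which is blown up, so they lift to $(\bbV^\circ)^\sharp$. There they preserve the elementary divisors, and hence each ideal $(t_s)$.

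The linear forms on $\mathfrak m_{y'}/\mathfrak m_{y'}^2$ defined by the $\theta_i$ therefore kill all $t_s$, and are independent on the $F_j$. It follows that
\[
t_0,\ldots,t_\ell,F_1,\ldots,F_c
\]
are part of a regular system of parameters. Thus $\sS^{\rm ss}$ is semi-stable. In particular it is $O$-flat, so it is the blow-up of $\sS^\sharp$ which orders the system pulled back by $f$. \hfill$\square$

\section{Application to Shimura varieties}

\subsection{Siegel modular varieties} A parahoric subgroup $K_p\subset\GSp_{2g}(\Q_p)$ is conjugate to the stabilizer of a chain of type C with $\pi=p$. The moduli scheme $\sA_K$ of \cite[Chapter 6]{RZ} is quasi-projective over $\Z_p$. Trivializing the chain of de Rham homology groups gives a torsor under the parahoric group scheme. The Hodge filtration gives a smooth equivariant morphism from this torsor to the Rapoport--Zink local model; see \cite[Chapter 3]{RZ} and \cite[Theorem 2.2]{Pa}. That local model is flat \cite{G2}, so it is the scheme $\Mloc$ of \S\ref{ssLM}.

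Theorem \ref{main}, with $O=\Z_p$, now gives Theorem \ref{Siegel}. The assumption that $p$ is odd enters only through the references for the local model diagram.

\subsection{Other Shimura varieties of PEL type} Let $p$ be odd, and let $(G,X)$ come from a PEL datum with semisimple algebra $B$ and reflex field $E$. Assume that $B\otimes\Q_p$ is a product of matrix algebras over fields $F_j$. Assume also that $G^{\rm ad}_{\Q_p}$ is a product of restrictions of scalars of split groups of type A or C and of unramified unitary groups. The fields $F_j$ may be ramified over $\Q_p$, even wildly.

Choose a maximal order of $B\otimes\Q_p$ stable under the involution, and a self-dual multichain of lattices with stabilizer $K_p$. For $K=K_pK^p$ with $K^p$ sufficiently small, and a place $v\mid p$ of $E$, let $\sA_K$ be the moduli scheme of \cite[Chapter 6]{RZ} over $O_{E_v}$. Its generic fiber contains ${\rm Sh}_K(G,X)_{E_v}$ as an open and closed subscheme.

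\begin{thm}\label{PEL}
Let $E'/E_v$ be a finite extension which contains all conjugates of the fields $F_j$. Then there is a projective morphism
\[
\sA_K^{\rm ss}\longrightarrow\sA_K\otimes_{O_{E_v}}O_{E'},
\]
which is an isomorphism on generic fibers, such that $\sA^{\rm ss}_K$ is semi-stable over $O_{E'}$. In particular, if the $F_j$ are unramified over $\Q_p$, then ${\rm Sh}_K(G,X)$ has a semi-stable model over an unramified extension of $\Z_p$.
\end{thm}

\begin{proof}
We use the splitting model $\mathcal M$ over $O_{E'}$ of Pappas and Rapoport \cite[\S\S 5, 9, 14, 15]{PR}; see also \cite[\S 3]{YZZ1}. It has the following two properties.

First, it maps to the Rapoport--Zink local model by an equivariant projective morphism which is an isomorphism on generic fibers. So it defines a projective modification $\sA^{\rm spl}_K\to\sA_K\otimes O_{E'}$. This has a smooth morphism to the quotient stack of $\mathcal M$ by the automorphism group scheme of the multichain.

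Second, $\mathcal M$ is a twisted product of local models $\Mloc_\nu$ for $\GL_g$ and $\GSp_{2g}$, in which $\pi$ is the image in $O_{E'}$ of a uniformizer of one of the $F_j$. That is, $\mathcal M$ carries equivariant chains of vector bundles, with subbundles, which are locally isomorphic to the standard chains. The scheme of their trivializations is a torsor under a product $\calG$ of base changes of parahoric group schemes, and it is smooth over $\prod_\nu\Mloc_\nu$. These local models are flat \cite{G1}, \cite{G2}, so they are those of \S\ref{ssLM}.

The chains descend to $\sA^{\rm spl}_K$. The resulting morphism $\sA_K^{\rm spl}\to[\calG\backslash\prod_\nu\Mloc_\nu]$ is a composite of smooth morphisms. Hence $\sA_K^{\rm spl}$ has a local model diagram, and Theorem \ref{main} applies to it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{F1} G. Faltings, \textit{Explicit resolution of local singularities of moduli-spaces}, J. Reine Angew. Math. 483 (1997), 183--196.

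\bibitem{F2} G. Faltings, \textit{Toroidal resolutions for some matrix singularities}, Moduli of abelian varieties (Texel Island, 1999), Progr. Math. 195, Birkh\"auser, 2001, 157--184.

\bibitem{Ge} A. Genestier, \textit{Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$}, Compositio Math. 123 (2000), 303--328.

\bibitem{Gora} F. Gora, \textit{Local models, Mustafin varieties and semi-stable resolutions}, arXiv:1912.12492.

\bibitem{G1} U. G\"ortz, \textit{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001), 689--727.

\bibitem{G2} U. G\"ortz, \textit{On the flatness of local models for the symplectic group}, Adv. Math. 176 (2003), 89--115.

\bibitem{G3} U. G\"ortz, \textit{Computing the alternating trace of Frobenius on the sheaves of nearby cycles on local models for $\GL_4$ and $\GL_5$}, J. Algebra 278 (2004), 148--172.

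\bibitem{Ha} U. Hartl, \textit{Semi-stability and base change}, Arch. Math. 77 (2001), 215--221.

\bibitem{HPR} X. He, G. Pappas, M. Rapoport, \textit{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020), 497--571.

\bibitem{dJ} A. J. de Jong, \textit{The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure}, J. Algebraic Geom. 2 (1993), 667--688.

\bibitem{Pa} G. Pappas, \textit{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000), 577--605.

\bibitem{PR} G. Pappas, M. Rapoport, \textit{Local models in the ramified case. II. Splitting models}, Duke Math. J. 127 (2005), 193--250.

\bibitem{PRS} G. Pappas, M. Rapoport, B. Smithling, \textit{Local models of Shimura varieties, I. Geometry and combinatorics}, Handbook of moduli, Vol. III, Int. Press, 2013, 135--217.

\bibitem{PZ} G. Pappas, I. Zachos, \textit{Regular integral models for Shimura varieties of orthogonal type}, Compositio Math. 158 (2022), 831--867.

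\bibitem{Po} B. Poonen, \textit{Bertini theorems over finite fields}, Ann. of Math. 160 (2004), 1099--1127.

\bibitem{RZ} M. Rapoport, T. Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton University Press, 1996.

\bibitem{Sa} K. Saito, \textit{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 265--291.

\bibitem{Va} I. Vainsencher, \textit{Complete collineations and blowing up determinantal ideals}, Math. Ann. 267 (1984), 417--432.

\bibitem{YZZ1} J. Yang, I. Zachos, Z. Zhao, \textit{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem{YZZ2} J. Yang, I. Zachos, Z. Zhao, \textit{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.

\end{thebibliography}
\end{document}
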